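\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Sp}{\operatorname{Speh}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathbf{\Gamma}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fin}{\mathrm{fin}}
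\newcommand{\gl}{\mathfrak{gl}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{On $p$-adic $L$-functions of finite slope for $\GL_2\times\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a cyclotomic $p$-adic $L$-function for $f\times\Pi$, where $\Pi$ is any regular algebraic cuspidal representation of $\GL_n$ over $\Q$ and $f$ is a newform of dominant weight and finite slope. By passing to a division algebra we identify the periods. For representations of the division algebra we also bound the denominators uniformly.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $k$ and level $N_f$. Shimura \cite{Shi} found $\Omega_f^\pm\in\C^*$ such that
\begin{equation}\label{eq: shimura}
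(2\pi\ii)^{-m}L(m,f\otimes\chi)\in\Qb\cdot\Omega_f^{(-1)^m\chi_\infty(-1)},\qquad 1\le m\le k-1,
\end{equation}
for all Hecke characters $\chi$ of finite order. Fix a prime $p$ and an embedding of $\Qb\subset\C$ in $\Qb_p$. Let $\alpha\ne0$ be such that $1-\alpha p^{-s}$ divides the inverse of the Euler factor of $f$ at $p$. If $v_p(\alpha)<k-1$, the values \eqref{eq: shimura} are interpolated by a distribution of order $v_p(\alpha)$ on $\Z_p^*$ \cite{AV,Vi}. An analogous distribution is expected for every motive with a critical value. This was conjectured by Coates--Perrin-Riou \cite{CP} in the ordinary case and by Panchishkin \cite{Pa} in the non-ordinary case.

Consider the Rankin--Selberg product of $f$ with a regular algebraic cuspidal representation $\Pi$ of $\GL_n(\A)$, and suppose that the weight of $f$ dominates that of $\Pi$. The choice of $\alpha$ alone should then give a distribution of order $nv_p(\alpha)$. For $n=2$ this goes back to Hida \cite{Hi} and Panchishkin when $f$ is ordinary. See \cite{AI} for finite slope, and \cite{Lo} for variation of $\Pi$ with no condition at $p$. Some cases with $n=4$ come from $\operatorname{GSp}_4\times\GL_2$ (see \cite{GR} and its references). The constructions for $\GL_{m+1}\times\GL_m$ \cite{Ja} need interlacing weights, which for $\GL_3\times\GL_2$ excludes a dominant $f$.

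For general $n$, the results that we know of in this range concern algebraicity. They are due to Furusawa--Morimoto \cite{FM} for representations of definite orthogonal groups, to Chen \cite{Ch} for essentially self-dual $\Pi$ under regularity assumptions, and to Harder--Raghuram \cite{HR} and Chen for ratios of critical values. Here we construct the distribution for all $n\ge3$ and all finite slopes. The representation $\Pi$ need not be self-dual, its weight need not be regular, and $\Pi_p$ is arbitrary.

Let $n\ge3$ and assume that $\kappa=k-n-1\ge0$. Let $\sigma$ be the cuspidal representation of $\GL_2(\A)$ with $L(s,\sigma)=L(s+\frac n2,f)$, and put
\[
L(s,f\times\Pi)=L(s+\tfrac12,\sigma\times\Pi).
\]
Global $L$-functions do not include the archimedean factor, and $L^S$ omits the factors at a finite set $S$ of primes. Let $V_\mu$ be the algebraic representation of $\GL_n$ of highest weight $\mu=(\mu_1\ge\dots\ge\mu_n)$. We say that $\Pi$ has \emph{weight} $\mu$ and \emph{sign} $\epsilon\in\Z/2$ if
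\[
H^*(\gl_n,\Or(n)\R_{>0};\Pi_\infty\otimes V_\mu^\vee\otimes\sgn^\epsilon)\ne0 .
\]
The cuspidal representations which have a weight are the regular algebraic ones \cite{Cl}. They have both signs if $n$ is even and one sign if $n$ is odd.

Call $\mu$ \emph{admissible} if $\mu_n\ge0$ and $\mu_1\le\kappa$. In this case the archimedean factor of $L(s,f\times\Pi)$ is $\prod_l\Gamma_\C(s+m_l)$, where $m_l=\mu_l+n+1-l$, and $s=0$ is critical. Put
\begin{gather*}
\GG(\mu)=\prod_{l=1}^n(2\pi\ii)^{-m_l}\Gamma(m_l),\qquad \Lambda^S(\Pi)=\GG(\mu)L^S(0,f\times\Pi),\\
\Lambda_\alpha^S(\Pi)=\GG(\mu)\,\frac{L^S(s,f\times\Pi)}{\gamma(s+\frac{n+1}2,\Pi_p\otimes\underline\alpha,\psi_p)}\bigg|_{s=0}.
\end{gather*}
Here $\underline\alpha$ is the unramified character of $\Q_p^*$ with $\underline\alpha(p)=\alpha$, and $\psi$ is the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi\ii x}$.

A $\C_p$-valued distribution $\LL$ on $\Z_p^*$ has \emph{order} $h$ if
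\begin{equation}\label{eq: order}
\Big|\int_{b+p^r\Z_p}\Big(\frac{t-b}{p^r}\Big)^j\,d\LL(t)\Big|_p\le Cp^{rh}
\end{equation}
for all $b\in\Z_p^*$, $r\ge1$ and $j\ge0$.

\begin{theorem}\label{thm: main}
There are $\Omega_0,\Omega_1\in\C^*$, depending only on $f$ and $n$, with the following property. Let $\Pi$ be a cuspidal representation of $\GL_n(\A)$ of weight $\mu$ and sign $\epsilon$, twisted so that $\mu_n=0$. Assume that $J=\kappa-\mu_1\ge0$. Let $S\ne\{p\}$ be a finite set containing the primes which divide $pN_f$ and those at which $\Pi$ ramifies. Then there is a distribution $\LL$ of order $h=nv_p(\alpha)$ on $\Z_p^*$ such that
\begin{equation}\label{eq: interp}
\int_{\Z_p^*}\chi_p(t)t^j\,d\LL(t)=\frac{\Lambda^S_\alpha(\Pi\otimes\chi\abs{\cdot}^j)}{\Omega_{\epsilon+j+e}}\in\Qb
\end{equation}
for $0\le j\le J$ and all Hecke characters $\chi$ of finite order and $p$-power conductor, where $\chi_\infty=\sgn^e$. It is unique if $h<J+1$. If $k\ge n+2$, one can take
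\begin{equation}\label{eq: period}
\Omega_\epsilon=\prod_{l=1}^n\Omega_f^{(-1)^{l+\epsilon}} .
\end{equation}
\end{theorem}

The integers $0,\dots,J$ are all the critical points of $L(s,f\times\Pi)$. We do not restore the Euler factors at $S\smallsetminus\{p\}$, and for $k=n+1$ we do not prove \eqref{eq: period}.

The second result lets $\Pi$ vary. Let $B$ be a central division algebra of degree $n$ over $\Q$. Assume that $B$ is split at $\infty$ and at the primes dividing $pN_f$, and that every non-split $B_v$ is a division algebra. Let $S$ contain the primes dividing $pN_f$ and those at which $B$ ramifies. Let $K^p=\prod_{v\ne p}K_v$, where $K_v\subset B_v^*$ is maximal compact for $v\notin S$ and is a sufficiently deep principal congruence subgroup for $v\in S$. Put
\[
K_p(r)=1+p^rM_n(\Z_p),\qquad K(r)=K^pK_p(r).
\]
Let $\OO$ be the ring of integers of $\Qb_p$, and fix a $\GL_n(\Z_p)$-stable $\OO$-lattice in each $V_\mu^\vee$. Let $H_{r,\mu}$ be the cohomology modulo torsion, with coefficients in this lattice, of the locally symmetric space of $B^*$ of level $K(r)$.

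\begin{theorem}\label{thm: unif}
Define $\Omega_\epsilon$ by \eqref{eq: period}. There are $r_0\ge1$ and $0\ne c\in\OO$ such that the following holds for all $r\ge r_0$. If $\Pi$ is an automorphic representation of $B_\A^*$ of admissible weight $\mu$ and sign $\epsilon$ with $\Pi^{K(r)}\ne0$, then
\[
\lambda_r(\Pi)=c\,\alpha^{nr}\Lambda_\alpha^S(\Pi)/\Omega_\epsilon\in\OO\cap\Qb .
\]
Moreover, let $\xi_1,\xi_2\in H_{r,\mu}$ be primitive classes of sign $\epsilon$ which belong to $\Pi_1$ and $\Pi_2$. If they are congruent modulo an ideal of $\OO$, then so are $\lambda_r(\Pi_1)$ and $\lambda_r(\Pi_2)$.
\end{theorem}

The proofs use the integral of Ginzburg \cite{Gi} and Kaplan \cite{Ka}, in which the Speh representation of $\GL_{2n}$ attached to $\sigma$ is integrated over $\GL_n\times\GL_n$ against $\Pi\otimes\Pi^\vee$. The lowest degree in which the Speh representation has cohomology is $n(n+1)/2$, and this is exactly the degree for which the integral is a cup product. The tower of cycles at $p$ is of the kind used by Ash--Ginzburg \cite{AG}. Speh representations over division algebras were studied by Cai \cite{Ca}, and their cohomology in the quaternionic case by Droschl \cite{Dr}.

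The main step is the evaluation of the archimedean integral in \S\ref{sec: arch}. We show that it is an endomorphism of a cohomological functor. It can therefore be computed on the finite-dimensional representation $V_\mu$ in place of $\Pi_\infty$.

From now on, $B$ is either $M_n(\Q)$ or a division algebra as above. Fix an isomorphism $B\otimes\R\simeq M_n(\R)$ defined over $\Qb\cap\R$. We write $\det$ and $\tr$ for the reduced norm and trace. Characters of $\GL_1$, including $\abs{\cdot}$ and $\sgn$, are evaluated on matrices through $\det$. Let $G=\GL_2(B)$ and let $H=B^*\times B^*$ be the diagonal subgroup. Let $Q^\pm=HN^\pm$ be the upper and lower triangular subgroups, and $\nn(x)=\bigl(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\bigr)$. Put $q=n(n+1)/2$. The central character of $\sigma$ is denoted by $\eta$, so that $\eta_\infty=\abs{\cdot}^{-\kappa}\sgn^k$.

\section{Speh representations}\label{sec: speh}

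Let $\Sp(\sigma,a)$ be the Langlands quotient of $\sigma\abs{\cdot}^{(a-1)/2}\times\dots\times\sigma\abs{\cdot}^{(1-a)/2}$. It occurs once in the discrete spectrum of $\GL_{2a}$, and every discrete representation of a general linear group is obtained in this way from a cuspidal one \cite{MW1}. If $v\nmid N_f$, then $\sigma_v=\chi_1\times\chi_2$, with $\abs{\chi_1}=\abs{\chi_2}$ by Deligne's theorem. In this case $\Sp(\sigma,a)_v$ is irreducibly induced from the character $\chi_1\otimes\chi_2$ of $\GL_a\times\GL_a$.

By \cite[Theorem 5.1]{Ba}, the Jacquet--Langlands correspondence embeds the discrete spectrum of an inner form which is split at $\infty$ in that of the split group. The image consists of the representations whose local characters do not vanish identically on the regular classes coming from the inner form. Multiplicity one and strong multiplicity one hold for the inner form. Hence $\Sp(\sigma,n)$ corresponds to a discrete representation $\Theta$ of $G(\A)$.

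\begin{lemma}\label{lem: cusp}
Suppose that $B$ is a division algebra. Then no representation induced from an automorphic representation $\tau_1\otimes\tau_2$ of $H(\A)$ has the Satake parameters of $\Theta$ at almost all primes. In particular, $\Theta$ is cuspidal.
\end{lemma}

\begin{proof}
Otherwise, by the uniqueness of isobaric decompositions \cite{JS}, $n$ is even and $\tau_1$ corresponds to a twist of $\Sp(\sigma,n/2)$. At a prime where $B$ ramifies, the latter is properly induced, so its character vanishes on the regular elliptic set. This is a contradiction.
\end{proof}

Let $v$ be any place and let $\chi_1,\chi_2$ be characters of $\Q_v^*$. We realize the normalized induced representation $I(\chi_1,\chi_2)$ of $G(\Q_v)$ on the smooth functions $F$ on the orbit of $(0,1)\in B_v^2$ which satisfy
\[
F(a\zz)=\chi_2\chi_1^{-1}(a)\abs a^{-n}F(\zz),\qquad a\in B_v^*.
\]
The action is $(gF)(\zz)=\chi_1(g)\abs g^{n/2}F(\zz g)$. Every $F$ can be written as
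\[
F(\zz)=\int_{B_v^*}\Phi(b\zz)\chi_1\chi_2^{-1}(b)\abs b^n\,d^*b,
\]
where $\Phi$ is the product of $F$ with a fixed compactly supported smooth function on the orbit. If $\abs{\chi_1}=\abs{\chi_2}$, the integral converges for every Schwartz function $\Phi$ on $B_v^2$.

Let $\hat F(a)=\int_{B_v}F(1,x)\psi_v(-\tr xa)\,dx$, in the sense of distributions and for the self-dual measure. Let $\Phi^\sharp$ be the same transform of $\Phi$ in the second variable. On $B_v^*$, the distribution $\hat F$ is the smooth function
\[
\hat F(a)=\int_{B_v^*}\Phi^\sharp(b,ab^{-1})\chi_1\chi_2^{-1}(b)\,d^*b .
\]
Thus $\lambda_v(F)=\hat F(1)$ is a non-zero continuous functional with $\lambda_v(\nn(x)F)=\psi_v(\tr x)\lambda_v(F)$. We call a functional with this equivariance a \emph{Whittaker functional}. The function $W_F(g)=\lambda_v(gF)$ satisfies
\begin{equation}\label{eq: kir}
W_F(\diag(da,d))=\chi_1\chi_2(d)\,\chi_2(a)\abs a^{n/2}\hat F(a).
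\end{equation}

We use the following facts from \cite[Proposition 2, Theorem 4, Lemmas 7 and 12]{CFGK}.
\begin{itemize}
\item Both $I(\chi_1,\chi_2)$ and $\Theta_v$ have a one-dimensional space of Whittaker functionals.
\item The functional on $\Theta_v$ transforms by $\eta_v(d)$ under $\diag(d,d)$.
\item If $\sigma_v$ is a quotient of $\chi_1\times\chi_2$, then $\Theta_v$ is a quotient of $I(\chi_1,\chi_2)$.
\end{itemize}
In the last case $\lambda_v$ therefore factors through $\Theta_v$. The reference treats split $B_v$. If $B_v$ is a division algebra, then $\Theta_v=I(\chi_1,\chi_2)$, and these facts follow from \eqref{eq: kir} and the decomposition of $G(\Q_v)$ into two Bruhat cells.

For finite $v$, the representation $\Theta_v$ has a model over $\Qb$, because $\sigma_v$ has one. By uniqueness, this model can be scaled so that it consists of the vectors $\phi$ for which $W_\phi(g)=\lambda_v(g\phi)$ takes values in $\Qb$. We call these vectors \emph{algebraic}.

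For a representation $\tau$ of $B_v^*$ of finite length and $\Re s\gg0$, put
\[
Z(s,\phi,\tau)=\int_{B_v^*}W_\phi(\diag(a,1))\tau(a)\abs a^s\,d^*a .
\]
If $\phi$ comes from $\Phi$ as above, this is a double Godement--Jacquet integral:
\begin{equation}\label{eq: double}
Z(s,\phi,\tau)=\iint\Phi^\sharp(b,b')\chi_1(b)\chi_2(b')\abs{b'b}^{s+n/2}\tau(b'b)\,d^*b\,d^*b'.
\end{equation}

Choose $r_0\ge1$ such that $\eta_p$ is trivial on $1+p^{r_0}\Z_p$, and put
\[
g_r=\nn(-1)\diag(p^r,1)\in G(\Q_p).
\]

\begin{lemma}\label{lem: test}
Let $v$ be finite and let $\tau$ be irreducible. In each case below, the vector is algebraic and independent of $\tau$, and $\vol(K_v)=1$.
\begin{enumerate}
\item Suppose that $v\nmid N_f$, that $B_v$ is split and that $K_v=\GL_n(\Z_v)$. There is a spherical vector $\phi_v^0$ with $\lambda_v(\phi_v^0)=1$, and $Z(s,\phi^0_v,\tau)$ acts on $\tau^{K_v}$ by $L(s+\frac12,\sigma_v\times\tau)$.
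\item Let $K_v$ be a sufficiently deep principal congruence subgroup. There is a vector $\phi_v^1$, fixed by $K_v\times K_v$, such that $Z(s,\phi_v^1,\tau)$ is the identity on $\tau^{K_v}$. It is killed by every functional which transforms under $\nn(x)$ by $\psi_v(\tr bx)$ with $b\notin B_v^*$.
\item Let $v=p$ and $K_p=K_p(r_0)$. There is a vector $\phi_p^\alpha$, fixed by $(K_p\times K_p)N^+(\Z_p)$, such that for $r\ge r_0$ the operator $Z(s,g_r\phi_p^\alpha,\tau)$ acts on $\tau^{K_p(r)}$ by
\[
\alpha^{nr}\vol(K_p(r))\,\gamma(s+\tfrac{n+1}2,\tau\otimes\underline\alpha,\psi_p)^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $\Phi$ to be the characteristic function of $M_n(\Z_v)^2$ in \eqref{eq: double} and use \cite{GJ}.

For (2), start with an algebraic $\phi$ such that $\lambda_v(\phi)=1$, and let $K_v\times K_v$ fix $\phi$. Put $\phi^1_v=\int\varphi(x)\nn(x)\phi\,dx$, where $\int\varphi(x)\psi_v(\tr bx)\,dx=1_{K_v}(b)$. Then $W_{\phi^1_v}(\diag(a,1))=1_{K_v}(a)$, and the last assertion is clear.

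For (3), note that $\sigma_p$ is a quotient of $\chi_1\times\chi_2$ with $\chi_2=\underline\alpha\abs{\cdot}^{n/2}$. Let $\phi_p^\alpha$ be the image of the section $F$ which is supported in the open cell and satisfies $F(1,x)=1_{M_n(\Z_p)}(x)$. Then $(g_rF)(1,x)=\alpha^{nr}1_{K_p(r)}(x)$. By \eqref{eq: kir} and the local functional equation of \cite{GJ},
\begin{align*}
\alpha^{-nr}Z(s,g_r\phi_p^\alpha,\tau)&=\int\widehat{1_{K_p(r)}}(a)\,(\tau\otimes\underline\alpha)(a)\abs a^{s+n}\,d^*a\\
&=\gamma(s+\tfrac{n+1}2,\tau\otimes\underline\alpha,\psi_p)^{-1}\int_{K_p(r)}\tau(a^{-1})\,d^*a .\qedhere
\end{align*}
\end{proof}

For $\phi\in\Theta$ let $W_\phi(g)=\int_{B\backslash B_\A}\phi(\nn(x)g)\psi(-\tr x)\,dx$. Suppose that $\phi$ has the component $\phi_v^1$ at some prime $v$. Then its singular Fourier coefficients vanish at all $g$ with $g_v\in H(\Q_v)$. For such $g$ we get
\begin{equation}\label{eq: fourier}
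\phi(g)=\sum_{b\in B^*}W_\phi(\diag(b,1)g).
\end{equation}
Since $G(\Q)$ is dense in $G(\Q_v)$, it follows that $W_\phi\ne0$ if $\phi\ne0$. By local uniqueness, we can identify $\Theta$ with $\otimes_v\Theta_v$ in such a way that $W_\phi=\prod_vW_{\phi_v}$.

\section{The archimedean integral}\label{sec: arch}

Let $\PP$ be the space of polynomials $R$ on $n\times2n$ matrices with $R(a\zz)=(\det a)^\kappa R(\zz)$. It is an irreducible representation of $\GL_{2n}$ under $(gR)(\zz)=(\det g)^{-\kappa}R(\zz g)$. We write $R(z)$ for $R(1,z)$. Then
\begin{equation}\label{eq: action}
(\nn(x)R)(z)=R(z+x),\qquad(\diag(a,d)R)(z)=(\det d)^{-\kappa}R(a^{-1}zd).
\end{equation}
Under $H$ we have the classical decomposition $\PP=\bigoplus_\mu\PP_\mu$ over the admissible weights, where
\[
\PP_\mu=V_\mu^\vee\boxtimes(V_\mu\otimes{\det}^{-\kappa})
\]
is the space of matrix coefficients of $V_\mu(z)$. Evaluation at $z=1$ is the contraction $V_\mu^\vee\otimes V_\mu\to\C$.

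For $\epsilon\in\Z/2$ let $I^\epsilon=I(\chi_1,\chi_2)$, where
\[
\chi_1=\abs{\cdot}^{n/2-(k-1)}\sgn^{\epsilon+k},\qquad\chi_2=\abs{\cdot}^{n/2}\sgn^\epsilon .
\]
The discrete series $\sigma_\infty$ is a quotient of $\chi_1\times\chi_2$ for both values of $\epsilon$. Hence $\Theta_\infty$ is a quotient of both $I^0$ and $I^1$. We normalize the two surjections to be compatible with $\lambda_\infty$. An element of $I^\epsilon$ satisfies $F(a\zz)=(\det a)^\kappa\sgn(a)^{n+1}F(\zz)$, and $(gF)(\zz)=(\det g)^{-\kappa}\sgn(g)^{n+1+\epsilon}F(\zz g)$.

We identify relative Lie algebra cochains with invariant vector-valued differential forms. Let $K_\infty=\SO(2n)\R_{>0}$ and $Y=G(\R)/K_\infty$. A real $n\times2n$ matrix $\zz$ of rank $n$ defines a map $g\mapsto\abs g^{-1/n}\zz gg^t\zz^t$ from $Y$ to the cone of positive definite $n\times n$ matrices. Let $\varpi_\zz$ be the pullback of the invariant volume form $(\det y)^{-(n+1)/2}dy$. It is a closed $q$-form, and
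\[
\varpi_{a\zz}=\sgn(a)^{n+1}\varpi_\zz,\qquad g^*\varpi_\zz=\varpi_{\zz g}.
\]
Therefore the formula
\[
c^\epsilon(R)(\zz)=\sgn(g)^{n+1+\epsilon}R(\zz)\,\varpi_\zz\qquad\text{at the point }gK_\infty
\]
defines a cocycle in $C^q(\gl_{2n},K_\infty;I^\epsilon\otimes\PP^\vee)$. It is an eigenvector for $\Or(2n)/\SO(2n)$. We use the same symbol for its image with values in $\Theta_\infty\otimes\PP^\vee$.

Fix an admissible $\mu$ and write $V=V_\mu$. Let $D=\GL_n(\R)/\SO(n)$, a manifold of dimension $q$ with an invariant orientation. Let $w^\epsilon$ be the pullback of $\lambda_\infty(c^\epsilon)$ to $D\times D$, restricted to $\PP_\mu$. It is a closed $q$-form with values in $V\otimes V^\vee$. Since $\eta_\infty\det^\kappa=\sgn^{n+1}$, it is invariant under the diagonal $\GL_n(\R)$ up to the character $\sgn^{n+1}$.

Let $\mathcal C_\mu$ be the category of $(\gl_n,\Or(n))$-modules of finite length with the generalized infinitesimal character of $V$. For $\tau\in\mathcal C_\mu$ put $C^*(\tau)=C^*(\gl_n,\SO(n);\tau\otimes V^\vee)$. Let $H^*(\tau)^\epsilon$ be the part of its cohomology on which $\Or(n)$ acts by $\sgn^\epsilon$. For $\Re s\gg0$ define a degree-preserving operator on $C^*(\tau)$ by integration along the fibre:
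\[
(T_s\varphi)(y)=\sgn(y)^{n+1}\int_{x\in D}\abs x^s\abs y^{-s}\varphi(x)\wedge w^\epsilon(x,y).
\]
Here the factor $V^\vee$ of $\varphi$ is contracted with the factor $V$ of $w^\epsilon$. Signs are chosen so that fibre integration commutes with $d$.

The space $C^*(\tau)$ is finite-dimensional. Take $y$ to be the base point and $x=a\SO(n)$. The actions of $a$ on $V$ and $V^\vee$ cancel in the contraction. Hence the matrix entries of $T_s$ are finite sums of matrix coefficients of operators $Z(s,\phi,\tau)$ with $\phi\in\Theta_\infty$.

\begin{lemma}\label{lem: holo}
For $\phi\in\Theta_\infty$ and $\tau\in\mathcal C_\mu$, the $\Or(n)$-finite matrix coefficients of $Z(s,\phi,\tau)$ extend holomorphically to $\Re s>-1$.
\end{lemma}

\begin{proof}
First let $\tau_\nu$ be the principal series induced from the characters $\tau_l=\abs{\cdot}^{\nu_l}\sgn^{\delta_l}$, $1\le l\le n$, with $\nu\in\C^n$ variable. Fix vectors in the compact pictures of $\tau_\nu$ and of its dual. Lift $\phi$ to $I^\epsilon$ and use \eqref{eq: double}. Apply the Iwasawa decomposition to $b'$ and then to $b$, and integrate over the compact groups and the off-diagonal entries. As in \cite{GJ}, what remains is a Tate integral in the $2n$ diagonal entries, for a Schwartz function which does not depend on $(s,\nu)$. The matrix coefficient is thus an entire multiple of
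\[
\prod_lL(s+\tfrac12,\chi_1\tau_l)L(s+\tfrac12,\chi_2\tau_l).
\]

Put $s_l=s+\nu_l+\frac{n+1}2$ and consider the region where $\Re s_l>0$ for all $l$. The factors with $\chi_2$ are holomorphic there. The factors with $\chi_1$ have poles only along hyperplanes $s_l=m$, where $m$ is an integer and $m\equiv\epsilon+\delta_l+1\pmod2$. The matrix coefficient does not depend on $\epsilon$, and no hyperplane occurs for both values of $\epsilon$. So its polar divisor in this region is empty. It is therefore holomorphic there, as are its derivatives in $\nu$.

By a theorem of Delorme--Souaifi \cite{DS}, every Harish-Chandra module is a subquotient of a finite sum of successive derivatives of principal series, that is, of representations induced from finite-dimensional representations of the diagonal torus. Consequently, the matrix coefficients of $\tau\in\mathcal C_\mu$ are linear combinations of $\nu$-derivatives of matrix coefficients of the $\tau_\nu$, taken at permutations of $\nu=(\mu_l+\frac{n+1}2-l)_l$. At these points the $s_l$ are a permutation of the numbers $s+m_l$, and $m_l\ge1$.
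\end{proof}

\begin{proposition}\label{prop: arch}
The operator $T_0$ commutes with $d$. It acts on $H^*(\tau)^\epsilon$ by the scalar $c_n\GG(\mu)$ for every $\tau\in\mathcal C_\mu$, where $c_n\ne0$ depends only on $n$.
\end{proposition}

\begin{proof}
For $\Re s\gg0$, Stokes' theorem gives $dT_s-T_sd=sT_s'$. Here $T'_s$ is defined like $T_s$, with the invariant form $d\log(\abs x/\abs y)$ inserted. Its entries are of the same kind as those of $T_s$. By Lemma \ref{lem: holo} we may put $s=0$. Thus $T_0$ is an endomorphism of the complex $C^*(\tau)$. It is natural in $\tau$, so it commutes with the connecting maps of short exact sequences in $\mathcal C_\mu$.

Every class in $H^i(\tau)^\epsilon$ with $i>0$ is in the image of a connecting map. To see this, embed $\tau$ in an injective $(\gl_n,\Or(n))$-module. The submodule of vectors with the generalized infinitesimal character of $V$ is again injective, by the Artin--Rees lemma. It is a directed union of finitely generated submodules, and these lie in $\mathcal C_\mu$. So the class vanishes in some $\tau'\supset\tau$ in $\mathcal C_\mu$, and it comes from $H^{i-1}(\tau'/\tau)^\epsilon$.

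By induction we may assume that $i=0$. Since $H^0(\tau)^\epsilon=\operatorname{Hom}(V\otimes\sgn^\epsilon,\tau)$, naturality reduces us to $\tau=V\otimes\sgn^\epsilon$. Then $C^0(\tau)$ is a line. The scalar $t(s)$ by which $T_s$ acts on it is given by
\[
t(s)R(1)=\int_{D\times\{1\}}\sgn(x)^\epsilon\abs x^s\,w^\epsilon(R),\qquad R\in\PP_\mu .
\]

Below, $\doteq$ denotes equality up to a non-zero constant which depends only on $n$. In the coordinate $y=aa^t$ on $D\times\{1\}$, the map defining $\varpi_{(1,x)}$ is $y\mapsto(\det y)^{-1/2n}(y+xx^t)$. Put $u=1+xx^t$. The differential at $y=1$ is $X\mapsto X-\frac{\tr X}{2n}u$. So the coefficient of $\varpi_{(1,x)}$ at that point is
\[
F_0(x)=\Big(1-\frac{\tr u}{2n}\Big)F_1(x),\qquad\text{where }F_1(x)=(\det u)^{-(n+1)/2}\doteq\int_{y>0}e^{-\tr yu}\,dy .
\]

Write $y=y_0+t'\cdot1$, where $t'>0$ and $y_0$ lies on the boundary of the cone. Integrating over $t'$, we express $(\tr u)F_1$ as an integral of the functions $e^{-\tr y_0u}$ with $y_0$ singular. The Fourier transform in $x$ of such a function is supported on singular matrices. Hence $\hat F_0=\hat F_1$ on $\GL_n(\R)$. On the other hand, $F_1$ is a positive superposition of non-degenerate Gaussians. So $\hat F_1$ is a non-negative function of total mass $F_1(0)=1$. It follows that
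\[
m(s)=\int_{\GL_n(\R)}\hat F_0(a)\abs a^s\,da,
\]
which converges for $\Re s\gg0$, converges for $\Re s\ge0$ and tends to $1$ as $s\to0^+$.

Let $R(\partial)$ be the constant coefficient operator in $b\in M_n(\R)$ with $R(\partial)e^{-\tr xb}=R(x)e^{-\tr xb}$, and let $\abs\mu=\sum\mu_l$. By \eqref{eq: kir} and \eqref{eq: action},
\begin{align*}
t(s)R(1)&\doteq\int\big(R(a\,\cdot)F_0\big)^{\wedge}(a)\abs a^s\,da
=(2\pi\ii)^{-\abs\mu}R(\partial)\Big[\int\hat F_0(ba)\abs a^s\,da\Big]_{b=1}\\
&=(2\pi\ii)^{-\abs\mu}m(s)\,R(\partial)\big[(\det b)^{-n-s}\big]_{b=1}.
\end{align*}
The Laplace transform formula for the cone of Hermitian matrices \cite[Lemma XI.2.3]{FK} gives
\[
R(\partial)\big[(\det b)^{-n-s}\big]_{b=1}=R(1)\prod_{l=1}^n\frac{\Gamma(s+\mu_l+n+1-l)}{\Gamma(s+n+1-l)},\qquad R\in\PP_\mu .
\]
Thus $t(0)\doteq\GG(\mu)$.
\end{proof}

We rescale $c^\epsilon$ so that $c_n=1$.

\section{A modular symbol}\label{sec: symbol}

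For neat compact open subgroups $U\subset G(\A_\fin)$, $K_H\subset H(\A_\fin)$ and $K'\subset B^*_{\A_\fin}$ put
\begin{gather*}
\YY=G(\Q)\backslash Y\times G(\A_\fin)/U,\qquad X_{K'}=B^*\backslash(D/\R_{>0})\times B^*_{\A_\fin}/K',\\
\XX=H(\Q)\backslash(D^2/\R_{>0})\times H(\A_\fin)/K_H,\qquad\XX^1=H(\Q)\backslash(D/\R_{>0})^2\times H(\A_\fin)/K_H .
\end{gather*}
Thus $\dim X_{K'}=q-1$, and $\XX\to\XX^1$ is a principal $\R$-bundle. Algebraic representations define local systems through the action of the rational points. A cohomology class is \emph{algebraic} if it is defined over $\Qb$. For $\phi\in\Theta_\fin$, the cocycle $c^\epsilon\otimes\phi$ gives a closed $\PP^\vee$-valued $q$-form $\omega^\epsilon_\phi$ on $\YY$.

\begin{lemma}\label{lem: rat}
There is $\Omega_\epsilon^B\in\C^*$ such that the class of $\omega^\epsilon_\phi/\Omega^B_\epsilon$ is algebraic for every algebraic $\phi$.
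\end{lemma}

\begin{proof}
Let $E\subset\varinjlim_UH^q(\YY,\PP^\vee)$ be the generalized eigenspace for the Hecke eigenvalues of $\Theta$ at almost all primes. By Franke \cite[Theorems 14 and 18]{Fr}, the cohomology is computed by automorphic forms, and these have a finite equivariant filtration. Its graded pieces are direct summands of sums of representations
\[
\operatorname{Ind}_Q^G\big(\tau\otimes\operatorname{Sym}(\mathfrak a_Q^G)\big),
\]
where $\tau$ is a discrete representation of the Levi subgroup of $Q$, twisted by an exponent in the closed positive chamber. We claim that no piece with $Q\ne G$ contributes to $E$. For a division algebra this is Lemma \ref{lem: cusp}.

In the split case, \cite{MW1} and \cite{JS} force $\tau=\bigotimes_i\Sp(\sigma,a_i)\abs{\cdot}^{s_i}$. The factors are obtained by cutting the string $\frac{n-1}2,\dots,\frac{1-n}2$ into consecutive segments of lengths $a_i$, in decreasing order. The representation $\Sp(\sigma,a)_\infty$ has no cohomology below degree $a(a+1)/2$ \cite{Sp}. By \cite[Theorem III.3.3]{BW}, induction raises degrees by the length of a Kostant representative. This length counts the pairs of entries of the infinitesimal character of $\tau$, taken from blocks $i<j$, in which the entry from block $i$ is the larger. Up to a common shift, each block consists of its segment translated by $\pm\frac{k-1}2$. Since $k>n$, the length is $3\sum_{i<j}a_ia_j$. So this piece has no cohomology below degree
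\[
\sum_i\frac{a_i(a_i+1)}2+3\sum_{i<j}a_ia_j=q+2\sum_{i<j}a_ia_j ,
\]
and the claim follows.

Hence $E$ is a subquotient of $H^q(\gl_{2n},K_\infty;\Theta_\infty\otimes\PP^\vee)\otimes\Theta_\fin$. The first factor is the regular representation of $\Or(2n)/\SO(2n)$ \cite{Sp}. Each eigenspace of this group in $E$ is therefore zero or isomorphic to $\Theta_\fin$, and it is defined over $\Qb$. The map $\phi\mapsto[\omega^\epsilon_\phi]$ is $G(\A_\fin)$-equivariant and takes values in one such eigenspace. The lemma follows because a $\Qb$-structure on an irreducible admissible representation is unique up to a scalar.
\end{proof}

We now fix the data for the period. Let $\Pi$ be a cuspidal representation of $B_\A^*$. If $B$ is a division algebra, this includes the characters. Let $S$ contain the primes dividing $N_f$ and those at which $B$ or $\Pi$ ramifies. Take $K=\prod K_v$ and $\phi=\otimes\phi_v$ from Lemma \ref{lem: test}, with $\phi_v=\phi_v^0$ for $v\notin S$ and $\phi_v=\phi_v^1$ for $v\in S$. At $p\in S$ we also allow $\phi_p=\phi_p^\alpha$. We require that at least one component is $\phi_v^1$, with $K_v$ so small that all levels below can be taken neat. We normalize $\vol(K)=1$.

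In the split case we modify $\phi$ at one more prime. For $v\notin S$, the absolute values of two Satake parameters of $\Pi_v$ have ratio less than $v$ \cite{JS}. Those of $\Theta_v$ form a geometric progression of ratio $v$, with each term occurring twice. As $n\ge3$, we obtain:
\begin{equation}\label{eq: sep}
\text{no multiple of the Satake parameter of $\Pi_v^\vee$ is contained in that of $\Theta_v$.}
\end{equation}

Fix $\ell\notin S\cup\{p\}$. The spherical Hecke operators of $\GL_n(\Q_\ell)$ which are supported on $\abs a=1$ separate Satake parameters up to multiples. Let them act through the first factor of $H$ on the $H(\Z_\ell)$-invariants of the Jacquet modules of $\Theta_\ell$ along $N^\pm$. These spaces are finite-dimensional. By \eqref{eq: sep}, there is such an operator $T$, with algebraic values, which kills both spaces and has eigenvalue $1$ on $\Pi_\ell^\vee$. We replace $\phi_\ell^0$ by $T\phi_\ell^0$. This does not change the zeta integral for any unramified twist of $\Pi_\ell$.

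Let $U=\prod U_v$ fix $\phi$, contain $K\times K$, and be maximal outside $S\cup\{\ell\}$. If $\phi_p=\phi_p^\alpha$, we also require $U_p\supset N^+(\Z_p)$. Put
\[
\YY^\pm=Q^\pm(\Q)\backslash Y\times\{g\in G(\A_\fin):g_\ell\in Q^\pm(\Q_\ell)U_\ell\}/U .
\]
If $B$ is a division algebra, omit $\ell$ and the condition on $g_\ell$. In both cases, the constant term of $\omega^\epsilon_\phi$ along $N^\pm$ vanishes on $\YY^\pm$. Let
\[
M=H^q(\YY,\YY^+\sqcup\YY^-;\PP^\vee)
\]
be the relative cohomology of the natural map $\YY^+\sqcup\YY^-\to\YY$. Its elements are represented by triples $(\omega,\beta^+,\beta^-)$, where $\omega$ is a cocycle on $\YY$ and $d\beta^\pm=\omega$ on $\YY^\pm$. All these spaces have the homotopy type of finite complexes \cite{BS}.

Let $g\in G(\Q_p)$ and $K_H\subset gUg^{-1}$. The map $h\mapsto hg$ from $\XX$ to $\YY$ lifts to $\iota^\pm:\XX\to\YY^\pm$. Define
\[
\rho_g:M\to H^{q-1}(\XX,\PP^\vee)=H^{q-1}(\XX^1,\PP^\vee),\qquad\rho_g(\omega,\beta^+,\beta^-)=(\iota^-)^*\beta^--(\iota^+)^*\beta^+ .
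\]
This definition applies equally to singular cochains with values in a local system of lattices.

If $\theta$ is a Hecke character with $\theta_\infty(x)=x^j$ for $x>0$, where $j\in\Z$, put $[\theta](b)=\theta(b)(\det b_\infty)^{-j}$. This is an algebraic section of the local system $\det^{-j}$. Let $\xi$ and $\xi'$ be classes of complementary degrees on $X_{K'}$, with coefficients in $V_\mu^\vee$ and $V_\mu$. We write
\[
\langle\xi,\xi'\rangle=\vol(K')\int_{X_{K'}}\xi\cup\xi',\qquad\Xi=\xi\boxtimes\xi'[\eta]^{-1}.
\]
Thus $\Xi$ has degree $q-1$, and for admissible $\mu$ it has coefficients in $\PP_\mu\subset\PP$.

In the split case we use the standard properties of cuspidal classes \cite{Bo,Cl}. They are represented by rapidly decreasing forms and define classes with compact support. Their pairing with a closed form of moderate growth is given by integration. The classes of a given sign which belong to $\Pi$ form a subspace defined over $\Qb$, and this subspace pairs non-degenerately with the classes belonging to $\Pi^\vee$.

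\begin{proposition}\label{prop: symbol}
There is an algebraic class $\mm^\epsilon\in M$, depending only on $\phi$ and $\epsilon$, with the following property. Let $g=1$ if $\phi_p\ne\phi_p^\alpha$, and let $g=g_r$ with $r\ge r_0$ otherwise. Let $\Pi'$ be a twist of $\Pi$ by a character unramified outside $p\infty$, and suppose that $\Pi'$ has admissible weight $\mu$. Let $\xi\ne0$ be a class of sign $\epsilon$ belonging to $\Pi'$, such that
\[
\prod_{v<\infty}Z(s,(g\phi)_v,\Pi'_v)\,\xi=z(s)\,\xi
\]
for a scalar $z(s)$. Let $\xi'$ be a class of complementary degree, which belongs to $\Pi'^\vee$ in the split case. Suppose that $K_H\subset gUg^{-1}$ fixes $\Xi$ and is maximal outside $S\cup\{p\}$. Then $z(s)$ is holomorphic at $0$ and
\begin{equation}\label{eq: symbol}
\vol(K_H)\int_{\XX^1}\rho_g(\mm^\epsilon)\cup\Xi=\pm\frac{\GG(\mu)z(0)}{\Omega^B_\epsilon}\langle\xi,\xi'\rangle .
\end{equation}
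The sign depends only on $n$ and the degree of $\xi$.
\end{proposition}

\begin{proof}
Since $Y=Q^\pm(\R)/(H(\R)\cap K_\infty)$, right multiplication by $\diag(e^t,1)$ defines a flow on $\YY^\pm$. The constant term vanishes, so $\omega^\epsilon_\phi$ and its derivatives are $O(e^{-A\abs t})$ along this flow as $t\to\pm\infty$, for every $A$. The implied constant grows polynomially in the starting point \cite[I.2.10]{MW2}. Integrating along the flow towards $\pm\infty$ gives primitives $\beta^\pm$ of $\omega^\epsilon_\phi$. Let $\tilde\omega\in M$ be the class of $(\omega^\epsilon_\phi,\beta^+,\beta^-)$. It has the Hecke eigenvalues of $\Theta$ outside $S\cup\{\ell\}$. The two flows agree on $\XX$. Hence $\rho_g(\tilde\omega)$ is, up to sign, the integral of $\omega^\epsilon_{g\phi}$ along the fibres of $\XX\to\XX^1$, which is a form of moderate growth.

By the same estimate, the function
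\[
\mathcal I(s)=\vol(K_H)\int_\XX\abs{h_1}^s\abs{h_2}^{-s}\,\omega^\epsilon_{g\phi}\wedge\Xi
\]
is entire. For $\Re s\gg0$, insert \eqref{eq: fourier}. This replaces $H(\Q)$ by the diagonal copy of $B^*$, and the resulting integral converges absolutely. Integrate first over $h_1$. The finite places contribute $\eta_\fin(h_2)z(s)$ and the real place contributes $\sgn(h_2)^{n+1}T_s$. Since $[\eta]=\eta_\fin\sgn^{n+1}$, we get
\[
\mathcal I(s)=\pm z(s)\langle T_s\xi,\xi'\rangle .
\]
Here $T_s\xi$ is restricted to the locus $\abs{h_2}=1$, which we identify with $X_{K'}$. By Proposition \ref{prop: arch} and Stokes' theorem, $\langle T_0\xi,\xi'\rangle=\GG(\mu)\langle\xi,\xi'\rangle$. This is non-zero for a suitable $\xi'$, so $z(s)$ is holomorphic at $0$. We obtain \eqref{eq: symbol} with $\tilde\omega/\Omega^B_\epsilon$ in place of $\mm^\epsilon$.

It remains to replace this class by an algebraic one. Take generalized eigenspaces for $\Theta$ in the exact sequence
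\[
H^{q-1}(\YY^+\sqcup\YY^-,\PP^\vee)\xrightarrow{\ \delta\ }M\longrightarrow H^q(\YY,\PP^\vee).
\]
By Lemma \ref{lem: rat}, we can write $\tilde\omega/\Omega_\epsilon^B=\mm^\epsilon+\delta(b^+,b^-)$, where $\mm^\epsilon$ is algebraic and the $b^\pm$ lie in these generalized eigenspaces.

In the limit over all levels, the cohomology attached to $Q^\pm$ is induced from that of $H$ with coefficients in $H^*(\operatorname{Lie}N^\pm,\PP^\vee)$, and $N^\pm(\A_\fin)$ acts trivially on the latter \cite[\S4.2]{HR}. If $B$ is a division algebra, Lemma \ref{lem: cusp} therefore gives $b^\pm=0$. In the split case, it follows that $(\iota^\pm)^*$ intertwines the spherical Hecke algebras of $G$ and $H$ at a prime $v\notin S\cup\{p,\ell\}$ through the Satake transform. By \eqref{eq: sep}, the classes $(\iota^\pm)^*b^\pm$ are then orthogonal to $\Xi$. In both cases $\delta(b^+,b^-)$ does not contribute to \eqref{eq: symbol}.
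\end{proof}

Take $\phi_v=\phi_v^1$ for all $v\in S$, and algebraic classes $\xi,\xi'$ with $\langle\xi,\xi'\rangle=1$. Then $z(s)=L^S(s,f\times\Pi)$, and we get the following.

\begin{corollary}\label{cor: alg}
If $\Pi$ has admissible weight and sign $\epsilon$, and $S\ne\emptyset$, then $\Lambda^S(\Pi)\in\Qb\cdot\Omega^B_\epsilon$.
\end{corollary}

\section{Interpolation}\label{sec: interp}

In this section $B=M_n(\Q)$. We prove Theorem \ref{thm: main} with $\Omega_\epsilon=\Omega_\epsilon^B$, leaving \eqref{eq: period} for \S\ref{sec: periods}. Take $\phi_p=\phi_p^\alpha$, and extend the coefficients of algebraic classes to $\Qb_p$.

A lattice $L$ which is stable under the level subgroup at $p$ defines a local system of lattices, with fibre $g_pL$ at a point with finite part $g$. We call a class \emph{$L$-integral} if it comes from this local system. Put
\[
L_0=\PP\cap\OO[z],\qquad L_r=\PP\cap\OO[(z-1)/p^r]\quad(r\ge r_0),
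\]
where the polynomial rings are in the entries of the indicated matrices. By \eqref{eq: action} we have $L_r=g_rL_0\supset L_0$. The lattice $L_0$ is stable under $Q^+(\Z_p)$, so we may choose $U_p$ to stabilize it. For $r\ge r_0$ let
\[
K_{H,r}=\{(a,d)\in K\times K:a_p\equiv d_p\bmod p^r\},
\]
and let $\XX_r^1$ be the space $\XX^1$ of this level. We have $\vol(K_{H,r})=\vol(K_p(r))$. Also $K_{H,r}\subset g_rUg_r^{-1}$, because
\[
g_r^{-1}\diag(a,d)g_r=\begin{pmatrix}a&p^{-r}(d-a)\\&d\end{pmatrix}.
\]
Choose $c_1\ne0$ such that $c_1\mm^0$ and $c_1\mm^1$ are $L_0^\vee$-integral. Then
\begin{equation}\label{eq: integral}
c_1\rho_{g_r}(\mm^{\epsilon'})\text{ is $L_r^\vee$-integral for all $r\ge r_0$ and $\epsilon'\in\Z/2$.}
\end{equation}

Shrink $K$ at $S$, increasing $r_0$ if necessary, so that $\Pi^K\ne0$. Fix algebraic classes $\xi$ and $\xi'$ on $X_K$ belonging to $\Pi$ and $\Pi^\vee$, with $\xi$ of sign $\epsilon$. Scale them so that $\pm\langle\xi,\xi'\rangle=1$, with the sign of \eqref{eq: symbol}. Choose $c_2\ne0$ such that $c_2\Xi$ is an $(L_0\cap\PP_\mu)$-integral class with compact support on $X_K\times X_K$.

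For $(h_1,h_2)\in H(\A)$ write $\det h_1/\det h_2=\gamma\cdot x\cdot y$ with $\gamma\in\Q^*$, $x\in\R_{>0}$ and $y\in\prod_v\Z_v^*$. Put $\nu=y_p$. The class of $\nu$ modulo $p^r$ is a locally constant function on $\XX^1_r$.

Let $\mathcal F_r$ be the space of functions $u:\Z_p^*\to\Qb_p$ which agree on each coset $b+p^r\Z_p$ with a polynomial $u_b$ of degree at most $J$. To $u\in\mathcal F_r$ attach the polynomial
\[
s_u(h_1,h_2)=u_\nu(\gamma^{-1}\det z).
\]
Let $H$ act on polynomials in $\det z$ through $z\mapsto a^{-1}zd$. Then $s_u$ is a section of the associated local system on $\XX_r^1$. Since $(\det z)^j\PP_\mu=\PP_{\mu+j}\subset\PP$ for $0\le j\le J$, the product $s_u\Xi$ is a class in $H_c^{q-1}(\XX_r^1,\PP)$. Define
\[
\LL_r^{\epsilon'}(u)=\alpha^{-nr}\int_{\XX_r^1}\rho_{g_r}(\mm^{\epsilon'})\cup s_u\Xi,\qquad
\LL_r(u)=\LL_r^\epsilon(u^+)+\LL_r^{\epsilon+1}(u^-),
\]
where $u^\pm(t)=\frac12(u(t)\pm u(-t))$.

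\begin{proposition}\label{prop: dist}
The $\LL_r$ are the restrictions of one functional $\LL$ on $\bigcup_r\mathcal F_r$. It satisfies \eqref{eq: interp}. It also satisfies \eqref{eq: order} for $0\le j\le J$, with $h=nv_p(\alpha)$.
\end{proposition}

\begin{proof}
Let $u(t)=\chi_p(t)t^j$, where the conductor of $\chi$ divides $p^r$, and let $\theta=\chi\abs{\cdot}^j$. Then $u(-t)=(-1)^{j+e}u(t)$ and
\[
s_u=[\theta](h_1)\,[\theta](h_2)^{-1}(\det z)^j .
\]
So $s_u\Xi$ is the class built from $\xi[\theta]$ and $\xi'[\theta]^{-1}$. The class $\xi[\theta]$ belongs to $\Pi\otimes\theta$, has weight $\mu+j$ and sign $\epsilon+j+e$, and is fixed by $K^pK_p(r)$. By Lemma \ref{lem: test}, the corresponding scalar $z(s)$ satisfies
\[
\GG(\mu+j)z(0)=\alpha^{nr}\vol(K_p(r))\,\Lambda^S_\alpha(\Pi\otimes\theta).
\]
By \eqref{eq: symbol}, $\LL_r(u)$ is the right-hand side of \eqref{eq: interp}. It is algebraic, since all the classes involved are. This value does not depend on $r$, and such functions $u$ span $\mathcal F_r$. This proves the first two assertions.

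Now let $u(t)=1_{b+p^r\Z_p}(t)\big(\frac{t-b}{p^r}\big)^j$. Translating $s_u(h_1,h_2)$ by the inverse of the $p$-component of $(h_1,h_2)$ gives $u_\nu(\nu\det z)$. This is zero unless $\nu\equiv b\pmod{p^r}$, in which case it is
\[
\Big(\frac{\nu\det z-b}{p^r}\Big)^j\in\Z_p[(z-1)/p^r].
\]
Hence $c_2s_u\Xi$ is $L_r$-integral. By \eqref{eq: integral}, $c_1c_2\alpha^{nr}\LL_r^{\epsilon'}(u)\in\OO$. The function $u(-t)$ has the same form up to sign, so the bound follows.
\end{proof}

If $h<J+1$, then $\LL$ extends uniquely to a distribution of order $h$ by the theorem of Amice--V\'elu and Vishik \cite[Th\'eor\`eme II.3.2]{Co}.

Suppose that $h\ge J+1$. The distributions of order $h$ form the dual of the space of functions of class $C^h$. This space has a Banach basis consisting of functions $p^{\lfloor rh\rfloor}1_{b+p^r\Z_p}(t)\big(\frac{t-b}{p^r}\big)^j$ with $0\le j\le h$, and those with $j\le J$ form a basis of $\bigcup_r\mathcal F_r$ \cite[\S I.5]{Co}. By Proposition \ref{prop: dist}, $\LL$ is bounded on the latter. Extending it by zero on the other basis vectors gives the required distribution.

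\section{Division algebras and periods}\label{sec: periods}

The period $\Omega_\epsilon^B$ does not depend on $\Pi$. For a division algebra it can therefore be found from the one-dimensional representations, and then carried over to $\GL_n$ by the Jacquet--Langlands correspondence. A local constant is determined by the same device in \cite[Lemma 2]{La}.

\begin{proposition}\label{prop: period}
Suppose that $B$ is a division algebra or that $k\ge n+2$. Then $\Omega^B_\epsilon$ is a non-zero algebraic multiple of the product \eqref{eq: period}.
\end{proposition}

\begin{proof}
Let $B$ be a division algebra. Let $\chi$ be a character of finite order with $\chi_\infty=\sgn^\epsilon$, unramified outside $S$ and highly ramified at every prime of $S$. The representation $\chi\circ\det$ has weight $0$ and sign $\epsilon$, and
\[
\Lambda^S(\chi\circ\det)=\prod_{l=1}^n(2\pi\ii)^{-l}\Gamma(l)L(l,f\otimes\chi).
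\]
The factors with $l\ne k/2$ are non-zero. This follows from the functional equation and from the non-vanishing of $L$-functions on and to the right of the edge of the critical strip \cite{Sha}. The factor with $l=k/2$, if present, is non-zero for all but finitely many such $\chi$ \cite{Ro}. Now compare Corollary \ref{cor: alg} with \eqref{eq: shimura}.

Next let $B$ be split and $\kappa\ge1$. Choose two primes not dividing $pN_f$. Let $B'$ be the division algebra with invariants $\pm1/n$ at these primes which is split elsewhere. Take an elliptic curve over $\Q$ with multiplicative reduction at both primes. By \cite{NT}, its $(n-1)$-st symmetric power gives a unitary cuspidal representation of $\GL_n(\A)$ of weight $0$, which is square-integrable at these primes.

Let $S$ contain all the bad primes. Twist this representation by a character of finite order which is unramified outside $S$ and highly ramified on $S$. We obtain a representation $\Pi$ of sign $\epsilon$ with $L^S(s,f\times\Pi)=L(s,f\times\Pi)$. In the unitary normalization, $s=0$ is the point $\frac{1-\kappa}2\le0$. It is critical, so $\Lambda^S(\Pi)\ne0$ by the functional equation and \cite{Sha}. The representation $\Pi$ transfers to $B'^*_\A$. Corollary \ref{cor: alg}, applied to both $B$ and $B'$, gives $\Omega_\epsilon^B\in\Qb^*\Omega_\epsilon^{B'}$.
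\end{proof}

Since $\Omega_\epsilon^B$ may be multiplied by any non-zero algebraic number, this completes the proof of Theorem \ref{thm: main}.

\begin{proof}[Proof of Theorem \ref{thm: unif}]
By Proposition \ref{prop: period} we may take $\Omega_\epsilon^B=\Omega_\epsilon$. Let $\phi_p=\phi_p^\alpha$. No auxiliary prime $\ell$ is used for a division algebra, so $\phi$ and $\mm^\epsilon$ do not depend on $\Pi$. After conjugating the splitting of $B$ over $\Qb_p$ to one defined over $\Q_p$, the lattices $L_r$ are defined as in \S\ref{sec: interp}, and \eqref{eq: integral} holds.

Take $K_H=K(r)\times K(r)\subset K_{H,r}$, so that $\XX^1=X_{K(r)}\times X_{K(r)}$. The manifold $X_{K(r)}$ is compact and oriented. Define an endomorphism $A$ of $H^*(X_{K(r)},V_\mu^\vee)$ by
\[
\int_{X_{K(r)}}A\xi\cup\xi'=\pm\int_{\XX^1}\rho_{g_r}(\mm^\epsilon)\cup\big(\xi\boxtimes\xi'[\eta]^{-1}\big),
\]
with the sign of \eqref{eq: symbol}. By Proposition \ref{prop: symbol} and Lemma \ref{lem: test}, $A$ acts by $\alpha^{nr}\Lambda_\alpha^S(\Pi)/\Omega_\epsilon$ on the classes of sign $\epsilon$ which belong to $\Pi$. This number is algebraic because $A$ is defined over $\Qb$.

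The section $[\eta]$ generates its local system of lattices, since the $p$-adic character attached to $\eta$ takes values in $\OO^*$. There are only finitely many admissible $\mu$, and $L_0\subset L_r$. Hence, by \eqref{eq: integral} and Poincar\'e duality, there is a power $c$ of $p$ such that $cA$ preserves $H_{r,\mu}$ for all $r$, $\mu$ and $\epsilon$. The eigenvalue $\lambda_r(\Pi)$ of $cA$ therefore lies in $\OO$. The congruence follows from the identity
\[
\big(\lambda_r(\Pi_1)-\lambda_r(\Pi_2)\big)\xi_1=\big(cA-\lambda_r(\Pi_2)\big)(\xi_1-\xi_2).\qedhere
\]
\end{proof}

\begin{remark}
For the trivial representation of $B_\A^*$, the right-hand side of \eqref{eq: interp} is a product of $n$ factors. They are the values at $\chi_p(t)t^{j+l-1}$, $1\le l\le n$, of the classical $p$-adic $L$-function of $(f,\alpha)$ with the Euler factors at $S\smallsetminus\{p\}$ removed. This agrees with the order $nv_p(\alpha)$, and with the dependence on $j$ found in Proposition \ref{prop: arch}.
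\end{remark}

\end{document}
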